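# A Floer homology for smooth 4-manifolds from the massive Vafa-Witten equations

Claude

*Autonomous unpublished manuscript*

ABSTRACT: Haydys and Witten proposed that solutions of the Vafa-Witten equations generate a Floer homology which is an invariant of a smooth 4-manifold. This paper constructs such a homology from the equations with positive mass, and proves that it is independent of the metric and the mass. Two failures of compactness have to be overcome. Sequences with unbounded Higgs field can have bounded spectral flow, but the mass forces their action to diverge. Concentration of curvature along the five-dimensional flow is prevented by a perturbation, built from small Wilson loops, that makes small instantons expand. Under the curvature condition of the Vafa-Witten vanishing theorem, the invariant is the homology of the instanton moduli space.

## 1. Introduction

Let X be a closed, connected, oriented Riemannian 4-manifold and let P be a principal SO(3) bundle over X. The Vafa-Witten equations [VW] with mass $m$ concern a connection A on P and a self-dual 2-form $\omega$ with values in ad(P):

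$$F_A^+-\tfrac12[\omega;\omega]-m\omega=0,\qquad d_A\omega=0. \tag{1.1}$$

Their solutions are the critical points of

$$\mathfrak f(A,\omega)=\int_X\Big(\langle\omega,F_A^+\rangle-\tfrac16\langle\omega,[\omega;\omega]\rangle-\tfrac12m|\omega|^2\Big). \tag{1.2}$$

The downward gradient flow of $\mathfrak f$ is

$$\dot A=-d_A^*\omega,\qquad \dot\omega=-F_A^++\tfrac12[\omega;\omega]+m\omega. \tag{1.3}$$

Modulo gauge, this is an elliptic system on $\mathbb R\times X$. For $m=0$ it is the system of Haydys [H] and Witten [W]. They proposed a chain complex, generated by solutions of (1.1), whose differential counts solutions of (1.3) and whose homology does not depend on the metric. The proposal has remained conjectural; see [B] and [EOT] for recent accounts. Numerical Vafa-Witten invariants of projective surfaces have been defined by algebraic geometry [TT].

There are two obstacles. First, the $L^2$ norm of $\omega$ can diverge along a sequence of solutions. Taubes showed that such sequences have $\mathbb Z/2$ harmonic 2-forms as renormalized limits [T1]. He then showed that they occur with $m\ne0$, and that their spectral flow can stay bounded [T2], [T3]. So fixing the degree of a generator does not restore compactness. Second, curvature can concentrate. On X this happens at finitely many points [Ma], but (1.3) lives in dimension five, where the Yang-Mills energy is supercritical.

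This paper overcomes both obstacles when $m>0$.

**a) The theorems**

Call P *admissible* if ad(P) has no nowhere zero section. The gauge group is taken to be the group of automorphisms of P that lift to sections of $P\times_{\rm Ad}SU(2)$. It acts freely on connections when P is admissible.

For small $\lambda>0$, Section 3 defines a function $h$ of the connection and a closed set $\mathcal N_\lambda$ of pairs $(A,\omega)$. As $\lambda\to0$, these sets exhaust the space of smooth pairs, and $h$ tends to zero at each smooth connection.

**Theorem 1.1**: *Let P be admissible, and fix any metric on X and any $m>0$.*

- *Fix $L\geq1$. Suppose that $\lambda$ is small enough and that L is not a critical value of $\mathfrak f+h$ on $\mathcal N_\lambda$. After a small generic perturbation, the critical points in $\mathcal N_\lambda$ with value less than L generate a finite dimensional chain complex over $\mathbb Z/2$. It is $\mathbb Z$-graded by spectral flow, and its differential counts gradient flow lines in $\mathcal N_\lambda$.*
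- *The homologies of these complexes form a direct system as $\lambda\to0$ and $L\to\infty$.*
- *Up to graded isomorphism, the direct limit $HW_*(X,P)$ is independent of the metric, the mass and the perturbations. It is an invariant of the oriented diffeomorphism type of $(X,P)$.*

A bundle is admissible if $b_2(X)=0$ and $p_1(P)\ne0$, or if $w_2(P)$ has no integer lift. The second case gives an invariant of every pair $(X,P)$. Let $a$ and $b$ be the generators of $H^1(\mathbb{RP}^3;\mathbb Z/2)$ and $H^1(S^1;\mathbb Z/2)$. The sum of the real line bundles on $S^1\times\mathbb{RP}^3$ with classes $a$, $b$ and $a+b$ defines an SO(3) bundle $P_0$ with $Sq^1w_2=a^2b\ne0$. Hence

$$HW_*\big(X\#(S^1\times\mathbb{RP}^3),\,P\#P_0\big)$$

is always defined. Framed instanton homology avoids reducibles in a similar way [KM2].

Let $\mathcal R=\frac s3-2W^+$ be the curvature endomorphism of $\Lambda^+$, where $s$ is the scalar curvature and $W^+$ the self-dual Weyl curvature. When $\mathcal R>0$, Vafa and Witten argued that their theory computes the Euler characteristic of the instanton moduli space. The next theorem is the homological version of this, for the uncompactified moduli space.

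**Theorem 1.2**: *Suppose that P is admissible and that X has a metric with $\mathcal R>0$. Let M be the moduli space of anti-self-dual connections on P for this metric. Then $HW_i(X,P)\cong H_i(M;\mathbb Z/2)$ for all i.*

In particular, $HW_*(S^4,P)$ is the homology of the ADHM moduli space when the instanton number is positive. It also follows that $H_*(M;\mathbb Z/2)$ is the same for all metrics with $\mathcal R>0$, whether or not they can be joined through such metrics.

**Theorem 1.3**: *Let P be admissible. Suppose that for some metric and some $m>0$ there is a common bound on $\|\omega\|_{L^2}$ for the solutions of (1.1) on all bundles $P'$ with $w_2(P')=w_2(P)$. Then $HW_*(X,P)$ is finite dimensional.*

The construction needs $m>0$. No claim is made about the functional with $m=0$, or about whether $HW_*$ distinguishes homeomorphic manifolds.

**b) The method and its antecedents**

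The first observation is that the value of $\mathfrak f$ does what the spectral flow fails to do. On solutions of (1.1) with $r=\|\omega\|_{L^2}$, one has $\mathfrak f=\frac12mr^2+O(r^{3/2})$. A version of this holds along the flow. So $\mathbb Z/2$ harmonic forms never appear at bounded action.

The second observation is that a bounded Higgs field can shrink a small instanton only at a bounded exponential rate. The function $h$ approximates a multiple of $\int|F_A|^4$. It expands instantons of size $\lambda$ at a rate that tends to infinity as $\lambda\to0$. As a result, a flow line of bounded action that stays in $\mathcal N_\lambda$ cannot touch the boundary of $\mathcal N_\lambda$. This is Proposition 4.1, the main analytic result.

Several ideas are borrowed. The direct limit over action is modeled on symplectic homology [V]. Isolating neighborhoods are due to Conley [C], and were brought into Floer theory in [F2]. Penalizing concentration with a higher power of the energy density goes back to [SU], and holonomy perturbations appear in [F1]. Doan and Muñoz-Echániz [DM] construct a finite action Morse homology for non-compact finite dimensional problems, and they name the Vafa-Witten equations as an infinite dimensional analog.

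The Fredholm theory and gluing of non-degenerate trajectories are the same here as in instanton Floer homology, and are not reproved. Section 5a says what is used and checks the hypotheses.

**c) What is to come**

Section 2 proves the action bound. Section 3 defines and estimates the perturbation. Section 4 proves that $\mathcal N_\lambda$ is isolating. Section 5 proves Theorem 1.1, and Section 6 proves Theorems 1.2 and 1.3.

**d) Notation and conventions**

The algebraic conventions are those of [T2]. In an oriented orthonormal frame for $\Lambda^+$, one has $[\omega;\varsigma]_a=\frac1{\sqrt2}\varepsilon_{abc}[\omega_b,\varsigma_c]$. The form $\langle[\alpha;\beta],\gamma\rangle$ is totally symmetric. The Weitzenböck formula is

$$2d_A^+d_A^*\omega=\nabla_A^*\nabla_A\omega+\mathcal R\omega+2[F_A^+;\omega]. \tag{1.4}$$

The $L^p$ norm on X is written $\|\cdot\|_p$. A dot is a derivative in $t$, in temporal gauge.

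The metric and the mass $m>0$ are allowed to depend smoothly on a point $\sigma$ in a compact interval $\Sigma$. The bundles $\Lambda^+$ are identified by a smooth family of oriented isometries. All estimates are uniform in $\sigma$.

The symbol $c_0$ denotes a constant that depends only on this family, on P, and on the number of derivatives being estimated. The symbol $c_L$ denotes a constant that can also depend on an action bound L. Both can increase from line to line.

**e) Green's functions and the maximum principle**

Let $\mathcal L=-\partial_t^2+m\partial_t+\frac12d^*d$, acting on functions on $\mathbb R\times X$. Fix $c>0$. Conjugating by $e^{mt/2}$ shows that $\mathcal L+c$ has a positive Green's function, bounded by

$$c_0e^{-|t-t'|/c_0}\big(|t-t'|+\mathrm{dist}(x,x')\big)^{-3}.$$

Let $\varphi$ be bounded and let $\Psi$ be the bounded solution of $(\mathcal L+c)\Psi=\varphi$. Young's inequality on X gives

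$$\|\Psi(t)\|_q\le c_0\int_{\mathbb R}e^{-|\tau|/c_0}|\tau|^{1-\beta}\|\varphi(t+\tau)\|_p\,d\tau\quad\text{if}\quad\beta=4\big(\tfrac1p-\tfrac1q\big)>1. \tag{1.5}$$

Different values of $p$ may be used on different ranges of $\tau$.

Let $Z_t=[t-1,t+1]\times X$. If $u$ is Lipschitz and $\mathcal Lu\le\mu u+\varphi$ weakly, with $|\mu|\le c_0$, then [GT, Theorem 8.17] gives

$$\sup_Xu(t,\cdot)\le c_0\big(\|u_+\|_{L^2(Z_t)}+\|\varphi\|_{L^4(Z_t)}\big). \tag{1.6}$$

## 2. The action controls the Higgs field

**Lemma 2.1**: *Let $(A,\omega)$ be any smooth pair. Set $r=\|\omega\|_2$, and let $\gamma$ be the $L^2$ norm of the gradient of $\mathfrak f$ at this pair. Then*

- $\|\nabla_A\omega\|_2^2+\|[\omega;\omega]\|_2^2\le c_0(r^2+\gamma^2)$ *and* $\|F_A\|_2^2\le c_0(1+r^2+\gamma^2)$.
- $|\mathfrak f-\frac12mr^2|\le r\gamma+c_0(r^2+\gamma^2)^{3/4}$, *with $c_0$ independent of P.*
- $r^2\le\frac4m\mathfrak f+c_0(1+\gamma^2)$.

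***Proof of Lemma 2.1***: Write $Q=[\omega;\omega]$ and $b=F_A^+-\frac12Q-m\omega$, so that $\gamma^2=\|d_A^*\omega\|_2^2+\|b\|_2^2$. Pair (1.4) with $\omega$ and integrate:

$$2\|d_A^*\omega\|_2^2=\|\nabla_A\omega\|_2^2+\|Q\|_2^2+\int_X\big(\langle\mathcal R\omega,\omega\rangle+2\langle b+m\omega,Q\rangle\big).$$

This gives the first inequality, and therefore a bound on $\|F_A^+\|_2$. The Chern-Weil formula then bounds $\|F_A\|_2$.

Substituting for $F_A^+$ in (1.2) gives

$$\mathfrak f=\tfrac12mr^2+\int_X\big(\langle\omega,b\rangle+\tfrac13\langle\omega,Q\rangle\big). \tag{2.1}$$

View $\omega$ at a point as a $3\times3$ matrix. Up to universal factors, Q is its cofactor matrix and $\langle\omega,Q\rangle$ is its determinant. The determinant of the cofactor matrix is the square of the determinant, so

$$|\langle\omega,Q\rangle|\le c_0|Q|^{3/2}. \tag{2.2}$$

The second bullet follows from (2.1), (2.2) and Hölder's inequality. The third follows from the second by Young's inequality. ∎

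## 3. A perturbation that expands small instantons

**a) The definitions**

Let $(e_1,\dots,e_4)$ be an oriented orthonormal frame at $x\in X$. Let U be the holonomy of A on ad(P) around the loop $\theta\mapsto\exp_x(\rho\cos\theta\,e_1+\rho\sin\theta\,e_2)$. Then $|U-1|=\pi\rho^2|\mathrm{ad}F_A(e_1,e_2)|+O(\rho^3)$. So there is a universal constant $c_*$ such that

$$q_\rho(x)=c_*\rho^{-4}\cdot\big(\text{average of }|U-1|^2\text{ over the frames at }x\big) \tag{3.1}$$

is smooth in $(\rho,x)$ up to $\rho=0$, with $q_0=|F_A|^2$.

Given a small $\lambda>0$, set $\eta=\lambda^{1/20}$ and $K=\lambda^{-1/20}$. Define

$$h(A)=K\lambda^6\int_Xq_{\eta\lambda}^2,\qquad\mathfrak a=\mathfrak f+h,\qquad G(A)=\lambda^4\int_X|F_A|^4. \tag{3.2}$$

The estimates of this section also hold for any $K\in(0,\lambda^{-1/20}]$, which is needed in Section 6b.

Let V be the $L^2$ gradient of $h$ and set $S=d_A^+V$. Gauge invariance gives $d_A^*V=0$. A *trajectory* is a solution, defined for all $t\in\mathbb R$, of

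$$\dot A=-d_A^*\omega-V,\qquad\dot\omega=-F_A^++\tfrac12[\omega;\omega]+m\omega. \tag{3.3}$$

Critical points of $\mathfrak a$ count as constant trajectories.

Fix a constant $z$ with the following property. If a connection on the unit ball is anti-self-dual for a nearly Euclidean metric and has $\int|F|^4\le1$, then $|F|\le z-1$ at the center. Such a $z$ exists by Hölder's inequality and the small energy estimate [U2]. Let $\mathcal N_\lambda$ be the set of pairs with

$$G(A)\le1\quad\text{and}\quad\sup_X\big(\lambda^2|F_A|+\lambda^2|\nabla_A\omega|+\lambda|\omega|\big)\le z. \tag{3.4}$$

Let $\partial\mathcal N_\lambda$ be the subset where one of these is an equality.

**b) The gradient of the Wilson loop functional**

The next lemma concerns a connection form A on the unit ball in $\mathbb R^4$, with a metric that is $C^\infty$-close to the Euclidean one and depends smoothly on $\sigma$. For $\eta<\frac1{10}$, let $W_\eta(A)$ be the gradient of $\int q_\eta^2$. Its value at a point depends only on A within distance $2\eta$ of that point. Set $W_0(A)=4d_A^*(|F_A|^2F_A)$.

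**Lemma 3.1**: *The following hold on the ball of radius $\frac12$, uniformly in $\eta$.*

- *$|\eta^8W_\eta(A)|\le c_0$ for all A, and a $C^{k,\alpha}$ bound on A gives a $C^{k,\alpha}$ bound on $\eta^8W_\eta(A)$.*
- *Given k there is $k'$ such that the following hold, where $\|\cdot\|$ is the $C^{k'}$ norm and the constant C depends on an upper bound for $\|A\|$:*

$$|q_\eta|+|\partial_\eta q_\eta|+|\partial_\sigma q_\eta|\le C\|A\|^2,\qquad\|W_\eta(A)\|_{C^k}\le C\|A\|^3,$$

$$\|DW_\eta|_A(a)\|_{C^k}\le C\|A\|^2\|a\|,\qquad\|W_\eta(A)-W_0(A)\|_{C^k}\le C\eta.$$

*If A also depends on t, then all of these norms may be taken to include t-derivatives.*

***Proof of Lemma 3.1***: One has $|U-1|^2=6-2\,\mathrm{tr}\,U$. Its variation in the direction $a$ is a multiple of the integral around the loop of $\mathrm{tr}\big((U_\theta-1)\,\mathrm{ad}\,a\big)$. Here $U_\theta$ is the holonomy based at the point with parameter $\theta$.

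For fixed $\theta$, the map that sends a frame to this point of its loop is a submersion with compact fibers. It depends smoothly on $\eta$, including at $\eta=0$. Integrate along the fibers. This writes $v_\eta=\eta^8W_\eta$ as an integral over a fixed compact manifold. The integrand is trilinear in terms of the form (holonomy $-\,1$), with coefficients that are smooth in $(\eta,x)$.

Holonomy is orthogonal and solves a linear ordinary differential equation with coefficient A. This gives the first bullet. It also bounds the $C^j$ norm of $v$, as a function of $(\eta,x)$, by $C\|A\|_{C^j}^3$. The same norm of its derivative in the direction $a$ is at most $C\|A\|_{C^j}^2\|a\|_{C^j}$.

For compactly supported $a$, the function $q_\eta(A+\varepsilon a)$ is smooth in $(\eta,\varepsilon,x)$. Hence $\eta^{-8}v_\eta\to W_0$ as distributions. So the Taylor coefficients of $v_\eta$ at $\eta=0$ vanish below order 8, and the coefficient of order 8 is $W_0$. Taylor's formula with remainder now gives the three estimates for $W_\eta$. The estimate for $q_\eta$ follows in the same way, since $\eta^4q_\eta$ is quadratic in $U-1$ and vanishes to order 4. ∎

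**c) First estimates for trajectories**

For a trajectory, let $e(t,x)$ be the $L^2$ norm of $F_{A(t)}$ on the ball of radius $\lambda$ about $x$. In $\mathcal N_\lambda$, Hölder's inequality and Fubini's theorem give

$$e\le c_0,\qquad\int_Xe^4\le c_0\lambda^4,\qquad\int_Xe^2\le c_0\lambda^4\|F_A\|_2^2. \tag{3.5}$$

**Lemma 3.2**: *Fix k. If $\lambda$ is small, then every trajectory contained in $\mathcal N_\lambda$ obeys the bounds below. Here $\nabla$ is the covariant derivative on $\mathbb R\times X$ and $j\le k$.*

- $\lambda^{j+2}\big(|\nabla^jF_A|+|\nabla^j\dot A|\big)+\lambda^{j+1}|\nabla^j\omega|\le c_0$ *and* $\lambda^{j+1}|\nabla^jV|\le c_0K$.
- $\|V\|_p+\lambda\|S\|_p\le c_0K\lambda^{4/p-1}$ *for all $p\in[\frac32,\infty]$ and all t.*
- $h+|\partial_\sigma h|+\lambda|\partial_\lambda h|\le c_0K\lambda^{14/9}$ *for all t.*

***Proof of Lemma 3.2***: Rescale lengths and time by $\lambda^{-1}$, and multiply the components of $\omega$ by $\lambda$. Then (3.3) keeps its form, with $m$ replaced by $\lambda m$ and V replaced by

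$$K\lambda W_\eta=(K\lambda\eta^{-8})\,\eta^8W_\eta.$$

The factor $K\lambda\eta^{-8}$ is at most 1. By (3.4), (3.3) and Lemma 3.1, the rescaled five-dimensional curvature is bounded, and the rescaled $\omega$ is bounded in $C^1$.

Uhlenbeck's theorem [U1] gives Coulomb gauges on balls of a fixed radius, with $C^{0,\alpha}$ bounds on the connection. In these gauges the equations are a first order elliptic system. Schauder estimates and the first bullet of Lemma 3.1 gain one derivative at a time. Each step shrinks the ball by $2\eta$ and a small fixed amount, which is harmless for small $\lambda$. This proves the first bound. The bound on $\nabla^jV$ then follows from the second bullet of Lemma 3.1.

Now use a radial gauge on the rescaled unit ball about $x$ in a time slice. The $C^{k'}$ norm of A is bounded by that of its curvature. Interpolating between the $L^2$ norm of the curvature and a higher $C^j$ norm gives

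$$\|A\|_{C^{k'}}\le c_0e^{8/9}. \tag{3.6}$$

In the original scale, Lemma 3.1 therefore gives $|V|+\lambda|S|\le c_0K\lambda^{-1}e^{8/3}$. With (3.5), this proves the second bullet. The lemma also bounds the quantities in the third bullet by $c_0K\lambda^{-2}\int_Xe^{32/9}$. By (3.5) and Hölder's inequality, this is at most $c_0K\lambda^{-2+32/9}$. ∎

## 4. The set $\mathcal N_\lambda$ is isolating

The *positive case* will mean the case where $\mathcal R-m^2$ is positive definite.

**Proposition 4.1**: *Given $L\ge1$, there is $\lambda_L>0$ such that the following hold when $\lambda\le\lambda_L$.*

- *A trajectory contained in $\mathcal N_\lambda\cap\{\mathfrak a\le L\}$ does not meet $\partial\mathcal N_\lambda$. It obeys $\|F_A\|_2+\|\omega\|_{12}\le c_L$ for all t.*
- *In the positive case this is true for every $K\in(0,\lambda^{-1/20}]$, and every trajectory contained in $\mathcal N_\lambda$ has $\mathfrak a<1$.*

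***Proof of Proposition 4.1***: Parts 1-3 give estimates for a trajectory in $\mathcal N_\lambda$ with $\mathfrak a\le L$ and $\lambda$ small. Parts 4 and 5 are a rescaling argument.

*Part 1*: By Lemma 3.2, the slices of the trajectory are precompact modulo gauge. So the trajectory has critical points in $\mathcal N_\lambda$ as limit points at both ends. The same lemma gives $\|V\|_2\le1$. Since $h\ge0$, Lemma 2.1 shows that $\mathfrak a\ge-c_0$ at these critical points. Therefore

$$\int_{\mathbb R}\big(\|\dot A\|_2^2+\|\dot\omega\|_2^2\big)\,dt\le L+c_0.$$

On each slice, $\mathfrak f\le L$ and $\gamma\le\|\dot A\|_2+\|\dot\omega\|_2+1$. The third bullet of Lemma 2.1 now gives

$$\int_{Z_t}\big(|\omega|^2+|\dot\omega|^2\big)\le c_L\quad\text{for all }t. \tag{4.1}$$

*Part 2*: This part bounds $\omega$ pointwise. Differentiate the second equation in (3.3). Use the first equation and (1.4), and then substitute for $F_A^+$. The terms $[\omega;\dot\omega]$ cancel. With $Q=[\omega;\omega]$, the result is

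$$\big(-\partial_t^2+m\partial_t+\tfrac12\nabla_A^*\nabla_A\big)\omega+\tfrac12\mathcal R\omega+\tfrac12[Q;\omega]+mQ=-S. \tag{4.2}$$

Let $2\mu$ be the largest eigenvalue of $m^2-\mathcal R$ on X. Pair (4.2) with $\omega$ and use $\frac12|Q|^2+m\langle Q,\omega\rangle\ge-\frac12m^2|\omega|^2$. This gives

$$\tfrac12\mathcal L|\omega|^2+|\dot\omega|^2+\tfrac12|\nabla_A\omega|^2\le\mu|\omega|^2+|S||\omega|,\qquad\mathcal L|\omega|\le\mu|\omega|+|S|. \tag{4.3}$$

The second inequality holds weakly, by Kato's inequality.

Take $c=-\mu$ in the positive case and $c=1$ otherwise. Let $\Psi$ be the bounded solution of $(\mathcal L+c)\Psi=|S|$. Apply (1.5) with $q=12$ and with $q=\infty$, using Lemma 3.2 to bound S. For $|\tau|\le\lambda$, choose $p$ so that $\beta=\frac32$. For $|\tau|\ge\lambda$, choose $p=\frac32$, so that $\beta>2$. Each range contributes at most $c_0K\lambda^{4/q}$. Thus

$$\|\Psi(t)\|_\infty\le c_0K,\qquad\|\Psi(t)\|_{12}\le c_0K\lambda^{1/3}. \tag{4.4}$$

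The function $u=|\omega|-\Psi$ obeys $\mathcal Lu\le\mu u+(\mu+c)\Psi$. Since $K\lambda^{1/3}\le1$, the bounds (1.6), (4.1) and (4.4) give

$$|\omega|\le c_L+\Psi. \tag{4.5}$$

In particular $\|\omega\|_{12}\le c_L$.

In the positive case, $u$ is bounded and $(\mathcal L+c)u\le0$. So $|\omega|\le\Psi$, and no action bound is needed. By (4.4), (2.1) and Lemma 3.2, every critical point in $\mathcal N_\lambda$ then has $\mathfrak a<1$. The same follows for every trajectory in $\mathcal N_\lambda$.

In both cases $|\omega|\le c_0K$ for small $\lambda$. View (4.2) as a linear equation for $\omega$ with source $-S$. After rescaling, its coefficients are bounded in $C^k$ by Lemma 3.2. Interior estimates and (3.3) give

$$\lambda^j|\nabla^j\omega|+\lambda^{j+1}|\nabla^j\dot A|\le c_0K. \tag{4.6}$$

*Part 3*: This part bounds $\mathcal E=\sup_t\|F_A\|_2$, which is finite by (3.4). Lemma 3.1, (3.6) and (4.6) give $|\dot S|\le c_0K^2\lambda^{-2}e^{16/9}$. By (3.5),

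$$\int_Xe^{8/3}\le\Big(\int_Xe^2\Big)^{2/3}\Big(\int_Xe^4\Big)^{1/3}\le c_0\lambda^4\mathcal E^{4/3}.$$

Hence

$$\|\dot S\|_{3/2}\le c_0K^2\lambda^{2/3}\mathcal E^{8/9}\le c_0\mathcal E^{8/9}. \tag{4.7}$$

Differentiate (4.2) in $t$. The derivative of $\nabla_A^*\nabla_A$ contributes a term bounded by $c_0(|\dot A||\nabla_A\omega|+|d_A^*\dot A||\omega|)$. Since $d_A^*V=0$, one has $|d_A^*\dot A|=|d_A^*d_A^*\omega|\le c_0|F_A^+||\omega|$. Use (3.3) to replace $\dot A$ and $F_A^+$. This gives

$$\mathcal L|\dot\omega|\le c_0\big(|\nabla_A\omega|^2+|\dot\omega|^2+1+|\omega|^4+|V|^2\big)+|\dot S|.$$

The first two terms on the right can be absorbed using (4.3). So for a suitable constant $c'$, the function $v=|\dot\omega|+c'|\omega|^2$ obeys

$$\mathcal Lv\le T,\qquad T=c_0\big(1+|\omega|^4+|V|^2+|S||\omega|+|\dot S|\big).$$

Part 2, Lemma 3.2 and (4.7) give $\|T\|_{3/2}\le c_L(1+\mathcal E^{8/9})$ for all $t$.

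Let $\Psi'$ be the bounded solution of $(\mathcal L+1)\Psi'=T$. By (1.5) with $\beta=\frac53$, the norm $\|\Psi'(t)\|_4$ has a bound of the same form. Since $\mathcal L(v-\Psi')\le\Psi'$, it follows from (1.6), (4.1) and the bound on $\|\omega\|_{12}$ that

$$\|\dot\omega(t)\|_2\le c_L(1+\mathcal E^{8/9}).$$

Now (3.3) bounds $\|F_A^+\|_2$, and the Chern-Weil formula gives $\mathcal E\le c_L(1+\mathcal E^{8/9})$. Therefore

$$\mathcal E\le c_L. \tag{4.8}$$

*Part 4*: Consider a sequence of such trajectories with $\lambda=\lambda_n\to0$, and any sequence of points $x_n\in X$. Rescale by $\lambda_n^{-1}$ about $(0,x_n)$. By Lemma 3.2 and (4.6), a subsequence converges modulo gauge in $C^\infty_{loc}(\mathbb R\times\mathbb R^4)$. The limits are as follows.

The tensors $\lambda^2\dot A$, $\lambda^2F_A^+$, $\lambda\omega$ and $\lambda^2\nabla\omega$ are $O(K\lambda)$, so they tend to zero. The limit connection is therefore pulled back from an anti-self-dual connection B on $\mathbb R^4$. It has $\int|F_B|^4\le1$, and it has finite energy by (4.8). It extends over $S^4$ by [U2], so $|\nabla^jF_B|=O(|x|^{-4-j})$.

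By Lemma 3.1, the components of $\lambda V/K$ converge to $W=4d_B^*(|F_B|^2F_B)$. The components of $\omega/K$ converge to some $\xi$. Those of $\lambda\dot A/K$ converge to

$$E=-d_B^*\xi-W.$$

The constant in (4.5) disappears in the limit: either $K\to\infty$, or this is the positive case and the constant is absent. So by (4.4), the $L^{12}(\mathbb R^4)$ norms of the time slices of $\xi$ are uniformly bounded. By (4.2),

$$\big(-\partial_t^2+\tfrac12\nabla_B^*\nabla_B\big)\xi=-d_B^+W.$$

The right side is independent of $t$. So the norm of the difference between $\xi$ and any time translate of $\xi$ is subharmonic for a flat metric on $\mathbb R^5$. The integral of its twelfth power over a ball of radius R is $O(R)$, so it vanishes by the mean value inequality. Thus $\xi$ is independent of $t$, and (1.4) gives

$$d_B^+E=0.$$

The difference between $|\xi|$ and the Newton potential of $2|d_B^+W|$ is subharmonic on $\mathbb R^4$ and lies in $L^{12}$. It is therefore non-positive. So $|\xi|=O(|x|^{-2})$, and interior estimates give $|E|=O(|x|^{-3})$. These rates allow an integration by parts, which shows that E is $L^2$-orthogonal to $d_B^*\xi$. Hence

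$$4\int_{\mathbb R^4}|F_B|^2\langle F_B,d_BE\rangle=\int_{\mathbb R^4}\langle W,E\rangle=-\int_{\mathbb R^4}|E|^2. \tag{4.9}$$

This number is strictly negative unless B is flat. To see this, let $a$ be the contraction of $F_B$ with the radial vector field $x$. Then $|a|=O(|x|^{-3})$, and $d_Ba=2F_B+\nabla_xF_B$ is anti-self-dual. So $a$ is also orthogonal to $d_B^*\xi$, and

$$-\int\langle E,a\rangle=\int\langle W,a\rangle=\int\big(8|F_B|^4+x\cdot\nabla|F_B|^4\big)=4\int|F_B|^4.$$

Thus $E\ne0$ if $F_B\ne0$.

*Part 5*: Suppose that the trajectories in such a sequence meet $\partial\mathcal N_{\lambda_n}$, say at $t=0$.

If the second inequality in (3.4) is an equality at $x_n$ for infinitely many $n$, then Part 4 gives a limit with $|F_B|(0)=z$. This contradicts the choice of $z$. So $G=1$ at $t=0$ for large $n$. Since $G\le1$ at all times, the following vanishes at $t=0$:

$$\frac1K\frac{dG}{dt}=\frac{4\lambda^4}K\int_X|F_A|^2\langle F_A,d_A\dot A\rangle. \tag{4.10}$$

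Because $G=1$ and $\mathcal E\le c_L$, there are points $x_n^1$ where $\lambda^2|F_A|\ge1/c_L$. The corresponding limit in Part 4 is not flat. Write its value of (4.9) as $-\varepsilon_1<0$.

Fix $\delta>0$. Passing to subsequences, choose further sequences $x_n^2,x_n^3,\dots$ where $\lambda^2|F_A|\ge\delta$, such that all mutual distances divided by $\lambda_n$ tend to infinity. By Lemma 3.2, the ball of radius $\lambda_n$ about each such point carries a definite amount of energy. So (4.8) forces the process to stop. For large R and $n$, one then has $\lambda^2|F_A|<\delta$ outside the balls of radius $R\lambda_n$ about the chosen points.

By (4.6), the integrand in (4.10) is at most $c_0\lambda^2|F_A|^3$. So the complement of the balls contributes at most $c_0\delta\mathcal E^2$. As $n\to\infty$ and then $R\to\infty$, each ball contributes its value of (4.9), which is non-positive. Therefore $0\le-\varepsilon_1+c_L\delta$. This is false for small $\delta$. ∎

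## 5. The Floer homology

**a) Floer homology in an isolating set**

A *datum* is a triple $(\mathfrak a,\mathcal N,L)$, with $\mathfrak a$ and $\mathcal N=\mathcal N_\lambda$ as above, such that no trajectory contained in $\mathcal N\cap\{\mathfrak a\le L\}$ meets $\partial\mathcal N$. It is *regular* if no critical point in $\mathcal N$ has value L.

A piecewise smooth path of data $(\mathfrak a_s,\mathcal N_s,L_s)$ with regular ends is *monotone* if

$$\partial_s\mathfrak a_s<\partial_sL_s\quad\text{at every critical point of }\mathfrak a_s\text{ in }\mathcal N_s\text{ with value }L_s. \tag{5.1}$$

**Proposition 5.1**: *Let P be admissible.*

- *A regular datum has a finite dimensional, $\mathbb Z$-graded Floer complex over $\mathbb Z/2$. Its homology $H_*(\mathfrak a,\mathcal N,L)$ does not depend on the small perturbation used to define it.*
- *A monotone path induces a degree zero map between the homologies of its ends. The map depends only on the homotopy class through monotone paths with fixed ends. Constant paths give the identity, and concatenation gives composition.*

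***Proof of Proposition 5.1***: Parts 1-3 supply compactness, isolation and transversality. Part 4 applies Floer's construction.

*Part 1*: Given a path of data, choose a non-decreasing function $s(t)$ that traverses the path and is constant near $\pm\infty$. Require that $\dot s$ vanish only at regular data. Writing $\mathfrak c=(A,\omega)$, consider the solutions of

$$\dot{\mathfrak c}=-\mathrm{grad}\,\mathfrak a_{s(t)},\qquad\mathfrak c(t)\in\mathcal N_{s(t)},\qquad\mathfrak a_{s(t)}(\mathfrak c(t))\le L_{s(t)}. \tag{5.2}$$

Here $\lambda$ is bounded away from zero. By (3.4) and the equation, the curvature on $\mathbb R\times X$ and the $C^1$ norm of $\omega$ are uniformly bounded. Uhlenbeck's theorem [U1] and elliptic regularity, used as in Lemma 3.2 but on compact cylinders, show that the solutions form a $C^\infty_{loc}$-compact set modulo gauge. This is uniform over compact families of paths. It remains true with the small perturbations of Part 3.

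*Part 2*: If $s(t)$ varies slowly enough, then no solution of (5.2) meets $\partial\mathcal N_s$ or the level $L_s$.

Suppose otherwise, for a sequence of ever slower functions $s(t)$. If the solutions meet $\partial\mathcal N_s$, translate the meeting time to zero. The limit is a trajectory of a single datum that meets $\partial\mathcal N$, which is excluded by definition.

If the solutions meet the level $L_s$, then $\mathfrak a_s-L_s$ has a maximum at the meeting time. So at that time

$$\|\dot{\mathfrak c}\|_2^2=\dot s\,(\partial_s\mathfrak a_s-\partial_sL_s).$$

If $\dot s=0$, this gives a critical point with value L for a regular datum, which is impossible. So $\dot s>0$ and $\partial_s\mathfrak a_s\ge\partial_sL_s$. Also $\|\dot{\mathfrak c}\|_2\to0$ along the sequence. The limit is a critical point that violates (5.1).

The same argument applies uniformly to a homotopy of monotone paths. By compactness, the conclusion persists under small perturbations of the equation. Thus the two constraints in (5.2) are both closed and open conditions on solutions. In particular they are preserved by breaking and by gluing.

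*Part 3*: Let $\ell:S^1\times B^4\to X$ be a smooth map with each $\ell(\theta,\cdot)$ an embedding. Let $\nu$ be a section of $\ell^*\Lambda^+$, and lift $\ell^*P$ to an SU(2) bundle. Take the trace of the holonomy of

$$\ell^*A+\langle\nu,\omega\rangle\,d\theta$$

around $S^1\times\{y\}$, and integrate over $y$ against a bump function. A *cylinder function* is a smooth function of finitely many such traces.

The connection above is affine in $(A,\omega)$. So cylinder functions, like $h$, have the usual properties of holonomy perturbations. Their gradients are bounded in $C^0$ and preserve Hölder regularity. They define smooth maps from $L^2_k$ to $L^2_k$ for $k\ge3$, both on X and on compact cylinders. Their Hessians are bounded on $L^2$.

Cylinder functions separate tangent vectors of the quotient by the gauge group. Indeed, suppose that all of the traces are stationary in the direction $(a,\varsigma)$. Since A is irreducible, the first order change of all based holonomies is conjugation by a single element of the fiber of ad(P) at the base point. Comparing parallel transports along paths extends this element to a section of ad(P), independent of the path and of $\nu$. The infinitesimal gauge transformation defined by this section is $(a,\varsigma)$. The same argument shows that cylinder functions separate points.

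This is the input for the Sard-Smale argument of [D, Chapter 5] and [KM1, Sections 12 and 15]. It gives arbitrarily small sums of cylinder functions that make the critical points in $\mathcal N\cap\{\mathfrak a\le L\}$ non-degenerate and the spaces of trajectories between them regular. Perturbations that depend on $t$ do the same for (5.2) and for homotopies.

*Part 4*: With gauge fixing, the linearized flow equation is $\partial_t+\mathcal D_{\mathfrak c}$. The operator $\mathcal D_{\mathfrak c}$ is self-adjoint and elliptic on $(T^*X\oplus\Lambda^+\oplus\underline{\mathbb R})\otimes\mathrm{ad}(P)$. It differs by terms of order zero from

$$\mathcal D_A^0(a,\varsigma,\phi)=(d_A^*\varsigma+d_A\phi,\ d_A^+a,\ d_A^*a).$$

As in [T2], let $\Gamma$ be $-1$ on $T^*X$ and $+1$ on $\Lambda^+\oplus\underline{\mathbb R}$. It anticommutes with $\mathcal D_A^0$, so $\mathcal D_A^0-\Gamma$ is invertible for every A.

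Define the degree of a non-degenerate critical point $\mathfrak c$ to be the net number of eigenvalues that pass from positive to negative along the segment from $\mathcal D_A^0-\Gamma$ to $\mathcal D_{\mathfrak c}$. This is gauge invariant. The index of $\partial_t+\mathcal D_{\mathfrak c}$ is a spectral flow, so the space of trajectories from $\mathfrak c_-$ to $\mathfrak c_+$ has dimension $\deg\mathfrak c_--\deg\mathfrak c_+$.

Three standard facts about non-degenerate elliptic gradient flows with free gauge action are now needed.

- Solutions converge exponentially to critical points at both ends.
- A sequence that is compact in the sense of Part 1 has a subsequence converging to a broken solution.
- In a regular moduli space of dimension one (after dividing by translation, in the autonomous case), each once-broken solution is the limit of exactly one end.

These are proved in [D, Chapters 3-5] and [KM1, Sections 13-19]. Given compactness, those proofs use the dimension of the cross-section only to choose the Sobolev index; $L^2_k$ with $k\ge4$ serves here.

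There are finitely many generators, by Part 1. By Part 2, the only ends of the moduli spaces are the broken solutions. Counting the points of the zero-dimensional moduli spaces defines the differential and the continuation maps. Counting the ends of the one-dimensional moduli spaces shows that $\partial^2=0$, that continuation maps are chain maps, and that homotopic paths give chain homotopic maps. A long pause in $s(t)$ at a regular datum gives the composition law. A constant path with a constant perturbation gives the identity. Constant paths with varying perturbation then give independence of the perturbation. ∎

One consequence will be used in Section 6.

(5.3) *A path that consists of regular data induces an isomorphism.*

Indeed, (5.1) is then vacuous. So the reversed path is monotone as well, and the two concatenations are homotopic to constant paths.

**b) The direct limit**

**Lemma 5.2**: *There is a constant $c_1$ such that, for small $\lambda$, every critical point in $\mathcal N_\lambda$ with $\mathfrak a\ge1$ obeys $|\partial_\sigma\mathfrak a|+|\partial_\lambda\mathfrak a|\le c_1\mathfrak a$.*

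***Proof of Lemma 5.2***: Lemma 3.2 bounds $|\partial_\sigma h|$, $|\partial_\lambda h|$ and $\gamma=\|V\|_2$ by 1. It follows from (1.2) that

$$|\partial_\sigma\mathfrak f|\le c_0r\big(\|F_A\|_2+\|[\omega;\omega]\|_2+r\big).$$

By Lemma 2.1 this is at most $c_0(1+r^2)$, and $r^2\le c_0(1+\mathfrak a)$. ∎

***Proof of Theorem 1.1***: The first bullet follows from Propositions 4.1 and 5.1.

For the others, let $\Sigma$ parametrize a path that joins any two choices of metric and mass. Write $L=e^\tau$ with $\tau\ge0$. Choose a smooth, positive, decreasing function $\lambda_*(\tau)$ that is smaller than $\lambda_{e^\tau}$, is small enough for Lemma 5.2, and has $|\lambda_*'|\le\frac1{2c_1}$. Each point of

$$\mathcal U=\{(\sigma,\lambda,\tau):0<\lambda<\lambda_*(\tau)\}$$

is then a datum.

For fixed $(\sigma,\lambda)$, almost every $\tau$ gives a regular datum. This is because the Hessian is Fredholm, so the critical values are locally those of a smooth function of finitely many variables, and Sard's theorem applies.

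Call a path in $\mathcal U$ *slow* if it is parametrized by increasing $\tau$ and $(\sigma,\lambda)$ moves with speed less than $1/c_1$. By Lemma 5.2, a slow path with regular ends is monotone. The slices of $\mathcal U$ at fixed $\tau$ are convex, so two slow paths with the same ends are linearly homotopic through slow paths. Order the regular points of $\mathcal U$ by the existence of a slow path. Proposition 5.1 makes the groups $H_*$ a system indexed by this ordered set.

The set is directed. Each point lies on a ray

$$\tau\mapsto(\sigma,\ \theta\lambda_*(\tau),\ \tau),\qquad0<\theta<1,$$

which has speed at most $\frac1{2c_1}$. Interpolating linearly over a long interval of $\tau$ gives a slow path from any one ray to any other. A small further increase of $\tau$, with $(\sigma,\lambda)$ fixed, reaches a regular point. Define $HW_*$ to be the direct limit.

The same interpolation shows that the points with any fixed value of $\sigma$ form a cofinal directed subsystem. So do the points obtained from a larger $c_1$ and a smaller $\lambda_*$. Hence the limit formed with a single metric and mass does not depend on $c_1$ or $\lambda_*$, and it is the same for the two ends of $\Sigma$.

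Finally, an orientation preserving diffeomorphism covered by a bundle isomorphism identifies the constructions for corresponding metrics. ∎

## 6. Finiteness and computation

**a) When there are no divergent sequences**

***Proof of Theorem 1.3***: By the hypothesis and the second bullet of Lemma 2.1, there is $L_0\ge1$ such that $\mathfrak f<L_0-1$ on all of the solutions in question.

Fix $L>L_0$. Consider critical points $(A_n,\omega_n)\in\mathcal N_{\lambda_n}$ with $\mathfrak a\le L$ and $\lambda_n\to0$. By Proposition 4.1 and Lemma 2.1, the norms $\|F_{A_n}\|_2$, $\|\omega_n\|_{12}$ and $\|\nabla_{A_n}\omega_n\|_2$ are bounded. So $F_{A_n}^+$ is bounded in $L^6$. Also $\|V\|_2\to0$ and $h\to0$.

By [U1] and [Se], a subsequence converges weakly, modulo gauge, away from finitely many points. The limit solves (1.1) and has $L^2$ curvature. It extends as a Sobolev solution on a bundle $P'$ with $w_2(P')=w_2(P)$, by [U3] and [Se]. It is smooth by elliptic regularity. The forms $\omega_n$ converge in $L^3$, so (2.1) shows that the actions converge to the value of $\mathfrak f$ at the limit.

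Thus for small $\lambda$ there is no critical value in $[L_0,L]$. After decreasing $\lambda_*$, every point of $\mathcal U$ with $e^\tau\ge L_0$ is regular. By (5.3), all maps in the direct system beyond this level are isomorphisms. ∎

**b) The case of positive curvature**

The last part of the next proof is a Morse-Bott reduction of the kind in [Po] and [AB].

***Proof of Theorem 1.2***: Choose $m$ so small that this is the positive case. By Proposition 4.1, every datum with $L\ge1$ and $\lambda$ small is regular, for all $K\in(0,\lambda^{-1/20}]$. By (5.3),

$$HW_*(X,P)\cong H_*(\mathfrak f+Kh_1,\mathcal N_\lambda,2) \tag{6.1}$$

for any small $\lambda$ and any such K. Here $h_1$ is the $K=1$ version of $h$.

By (1.4), the operator $d_A^*$ is injective on self-dual forms when $[A]\in M$. So M is a manifold. The kernel of the operator $\mathcal D_{(A,0)}$ of the unperturbed functional $\mathfrak f$ is its tangent space.

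*Part 1*: Let $M_\lambda=M\cap\{G\le1\}$. This set is compact by [U1], and the second inequality in (3.4) is strict on it. For all small $\lambda$, the downward gradient of $h_1|_M$ points strictly into $M_\lambda$ where $G=1$.

To see this, note that the bounds of Lemma 3.2 hold for $[A]\in M_\lambda$, by regularity for the anti-self-duality equation. The downward gradient is $-V-d_A^*\varsigma$, where $\varsigma$ is chosen to put this form in the kernel of $d_A^+$. That is,

$$\tfrac12(\nabla_A^*\nabla_A+\mathcal R)\varsigma=-S.$$

Part 2 of the proof of Proposition 4.1 applies to $\varsigma$, viewed as independent of $t$, and gives $|\varsigma|\le\Psi$. The energy of A is fixed by P. Parts 4 and 5 of that proof then apply with $-V-d_A^*\varsigma$ in place of $\dot A$. They show that the derivative of G along this vector is negative.

It follows that the proper function $\int|F_A|^4$ on M has no large critical values. So $M_\lambda$ is a compact manifold with boundary, and it is a deformation retract of M. Fix such a $\lambda$.

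*Part 2*: Choose a function $\varphi$ on M that is Morse-Smale on $M_\lambda$. Take it so $C^1$-close to $h_1$ there that its downward gradient also points inward.

Every pair near $M_\lambda$ is gauge equivalent to $(A_0,0)+\psi$, where $[A_0]\in M$ and $\psi$ is $L^2$-orthogonal to the gauge orbit and to the tangent space of M. Let $\pi$ send the pair to $[A_0]$. The gradient of $\varphi\circ\pi$ is found by solving elliptic equations on X, and it has the Sobolev mapping properties used in Section 5a. Along M it equals the gradient of $\varphi$.

Let $\mathcal N'$ be the intersection of $\mathcal N_\lambda$ with a small closed neighborhood of $M_\lambda$ on which $\pi$ is defined. Proposition 5.1 applies, with the same proof, to $\mathcal N'$ and the functionals

$$\mathfrak f+Kg_s,\qquad g_s=(1-s)h_1+s\,\varphi\circ\pi,\qquad0\le s\le1,$$

once $\mathcal N'$ is shown to be isolating for small K.

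As $K\to0$, trajectories in $\mathcal N'$ converge to trajectories of $\mathfrak f$ in $\mathcal N_\lambda$. For $s=0$ the same is true of trajectories in $\mathcal N_\lambda$. The limits have $\omega=0$, by (4.3) with $S=0$, so they are constant and lie in $M_\lambda$. Hence $\psi$ and $\dot A_0$ are uniformly small for small K, and $\mathcal N'$ can replace $\mathcal N_\lambda$ in (6.1).

Include the $dt$ component of the connection in $\psi$. Measure sizes by the supremum over $t$ of Sobolev norms on $Z_t$. The normal and tangential parts of the flow equation have the form

$$(\nabla_t+\mathcal D_{(A_0,0)})\psi=O(|\psi|^2+K),\qquad\dot A_0=-K\,\mathrm{grad}(g_s|_M)+O(|\psi|^2+K|\psi|). \tag{6.2}$$

The operator $\mathcal D_{(A_0,0)}$ is uniformly invertible on the normal space, and $A_0$ moves slowly. So the operator on the left has a uniformly bounded inverse. Hence $\psi=O(K)$ and $\dot A_0=O(K)$. Differentiating the first equation in $t$ then gives $\nabla_t\psi=O(K^2)$. Therefore

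$$\frac{dG}{dt}=-K\,dG\big(\mathrm{grad}(g_s|_M)\big)+O(K^2).$$

By Part 1 this is negative where $G=1$. So $\mathcal N'$ is isolating for all $s$ when K is small. The level 2 is regular throughout. By (5.3), the functional in (6.1) can be replaced by $\mathfrak f+K\varphi\circ\pi$.

*Part 3*: For $s=1$, the gradient of the perturbation is tangent to M along M. The right side of the first equation in (6.2) is then $O(|\psi|^2+K|\psi|)$, which forces $\psi=0$. So the trajectories in $\mathcal N'$ are exactly the gradient lines of $K\varphi$ in $M_\lambda$.

The linearization along such a line is block triangular. One diagonal block is the linearization of the flow on M, and the other is invertible. So the critical points are non-degenerate and the trajectories are regular.

It remains to compare degrees. For $[A]\in M$, consider the operators

$$\mathcal D_A^0+\mathrm{diag}(m_1,-m_2,-m_3),\qquad m_1,m_2>0,\quad m_3\ge0.$$

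If $(a,\varsigma,\phi)$ is in the kernel, then pairing the equation with $\Gamma(a,\varsigma,\phi)$ gives $a=\varsigma=0$. Then $d_A\phi=0$, so $\phi=0$. These operators are therefore invertible. They join $\mathcal D_A^0-\Gamma$ to the operator obtained from $\mathcal D_{(A,0)}$ by making its zero eigenvalues slightly positive. Adding $K\varphi\circ\pi$ moves those zero eigenvalues instead to K times the eigenvalues of the Hessian of $\varphi$. So the degree of a critical point is its Morse index for $\varphi$.

The Floer complex is thus the Morse complex of $\varphi$ on $M_\lambda$, for a flow that points inward along the boundary. Its homology is $H_*(M_\lambda;\mathbb Z/2)=H_*(M;\mathbb Z/2)$. ∎
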